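\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{anysize}
\usepackage[english]{babel}
\usepackage{hyperref}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{clm}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\newtheorem*{spread}{Spread lemma}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\numberwithin{equation}{section}

\title{Mod $p$ cup length is polylogarithmic in the number of vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a simplicial complex of mod $2$ cup length $n$ has at least $e^{cn^{1/11}}$ vertices, whatever the degrees of the classes being multiplied, and that the same holds modulo any fixed prime. Triangulations of $\R P^n$ show that the mod $2$ bound is optimal up to the power of $n$.
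\end{abstract}

\maketitle

\section{Introduction}

The cup length of a space is the largest number of cohomology classes of positive degree that have a non-zero product. A space of large cup length has no triangulation with few vertices, and one would like to know how many vertices the cup length really forces. Three developments frame this question.

\begin{itemize}
\item[$\circ$] Arnoux and Marin \cite{AM} proved that cup length $n$ forces $\binom{n+2}{2}$ vertices. Govc, Marzantowicz and Pave\v{s}i\'c \cite{GMP} took the degrees $d_1\le\dots\le d_n$ of the factors into account and obtained the bound $d_1+2d_2+\dots+nd_n+n+1$.
\item[$\circ$] Adiprasito, Avvakumov and Karasev \cite{AAK} ruled out an exponential bound by triangulating $\R P^n$ with $e^{O(\sqrt n\log n)}$ vertices. Their construction was refined by Frankl, Pach and P\'alv\"olgyi \cite{FPP}.
\item[$\circ$] Recently Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite{FHMNV} showed that the minimum for $\R P^n$ is $e^{\Theta(\sqrt n)}$. They also proved that the map from a complex with $N$ vertices to its $d$th Postnikov stage factors, up to homotopy, through a complex of dimension $2^{O(d^2)}\log^2N$. This bounds the length of a non-zero product of classes of degree at most $d$.
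\end{itemize}

The question is thus settled for mod $2$ classes of bounded degree. However, the last estimate says nothing about $n$ classes of degree $d$ once $d$ is a large multiple of $\sqrt{\log n}$. For the product of spheres $(S^n)^n$, for example, the results above give only a cubic lower bound. They leave open whether cup length $n$ can be realized with polynomially many vertices by using classes of high degree. The difficulty is already visible on the boundary of a $(d+1)$-simplex. Its top class does not extend to an $\ell_1$-neighbourhood of radius $2/d$, so an argument that thickens the complex by a fixed amount loses this class.

We show that high degrees do not help. In mod $p$ cohomology, the factor $2^{O(d^2)}$ can be replaced by $d$, at the price of a higher power of $\log N$. Consequently, the largest mod $2$ cup length of a complex with $N$ vertices is $(\log N)^{\Theta(1)}$.

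\section{Main result}

Throughout, $\log$ is the binary logarithm, and all implied constants are absolute.

\begin{thm}
\label{thm:main}
There is an absolute constant $C$ with the following property. Let $K$ be a simplicial complex with $N\ge2$ vertices, let $p$ be a prime, and let $d\ge1$ be an integer. Let $Y$ be a space with $\pi_j(Y)=0$ for all $j>d$ and all base points. Then every continuous map $f\colon |K|\to Y$ induces the zero homomorphism
\[
f^*\colon H^D(Y;\F_p)\to H^D(K;\F_p)\qquad\text{for all}\quad D>Cd\,(p\log N)^{10}.
\]
\end{thm}

In particular, products and cohomology operations applied to classes of degree at most $d$ give zero above this degree. The linear factor $d$ is necessary, as the boundary of a $(d+1)$-simplex shows.

The proof does not thicken $K$. We view points of $|K|$ as probability measures on the vertices, and call points close if a certain family of statistical tests cannot tell them apart. The close $p$-tuples are cut out of $|K|^p$ by few equivariant equations. On the other hand, in families of dimension $d+1$ we assign to each close $p$-tuple a ``midpoint'' in $|K|$ that is invariant under cyclic shifts. Steenrod's description of the equivariant cohomology of $|K|^p$ then gives the theorem. The main work is the construction of the midpoint. We draw a random sample from the average of the $p$ measures and prune it, continuously in the parameters, until what remains is a face of $K$.

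\begin{cor}
\label{cor:cup}
The mod $p$ cup length of a simplicial complex with $N\ge2$ vertices is $O(p^{10}\log^{11}N)$. Hence a complex of mod $p$ cup length $n$ has at least $e^{c_pn^{1/11}}$ vertices, where $c_p>0$ depends only on $p$.
\end{cor}

\begin{proof}
Consider a non-zero product of classes of positive degree. Let $n_j$ be the number of factors whose degree lies in $[2^j,2^{j+1})$. The product of these $n_j$ factors is non-zero and has degree at least $2^jn_j$. It is pulled back from a product of Eilenberg--MacLane spaces, to which Theorem \ref{thm:main} applies with $d=2^{j+1}$. Therefore $n_j\le 2C(p\log N)^{10}$. All degrees are less than $N$, so at most $1+\log N$ values of $j$ occur.
\end{proof}

For instance, a product of $n$ closed manifolds of arbitrary positive dimensions needs $e^{c_2n^{1/11}}$ vertices, and so does every complex homotopy equivalent to it. By the nerve theorem, a union of $N$ open convex sets in a Euclidean space of any dimension has mod $2$ cup length $O(\log^{11}N)$. The triangulations in \cite{AAK} show that for $p=2$ the exponent $1/11$ cannot be replaced by any number greater than $1/2$.

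\section{Proof of Theorem \ref{thm:main}}

Let $V$ be the vertex set of $K$. We identify $X=|K|$ with the set of probability measures on $V$ whose support is a face. Cohomology has coefficients in $\F_p$. The group $G=\Z_p$ acts on $X^p=\{(x_g)_{g\in G}\}$ by cyclic shifts, and we identify $X$ with the diagonal. We write $H_G^*$ for Borel equivariant cohomology, so that $H_G^*(X)=H^*(X)\otimes H^*(BG)$. Let $W\subset\R^G$ be the subspace of vectors with zero sum, and let $e\in H^{p-1}(BG)$ be its mod $p$ Euler class. Multiplication by $e$ is injective on $H^*(BG)$.

The first two claims reduce the theorem to an extension problem, which the remaining four solve.

\begin{clm}
\label{clm:red}
Let $Z\subset X^p$ be invariant, and let $S\colon X^p\to W^k$ be an equivariant map whose zero set lies in the interior of $Z$. Suppose that $\alpha\in H^D(X)$ is non-zero and that $\alpha\otimes1$ extends to a class in $H_G^D(Z)$. Then $D\le k$.
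\end{clm}

\begin{proof}
The zero set $Z'$ of $S$ contains the diagonal, because $W^G=0$. Pull back the Thom class of $W^k$ to
\[
H_G^*(X^p,X^p\setminus Z')\cong H_G^*(Z,Z\setminus Z')
\]
and multiply it by the extension of $\alpha\otimes1$. The resulting class in $H_G^*(X^p)$ restricts to $\alpha\otimes e^k$ on the diagonal.

We use the classical computation behind the reduced powers; see \cite[Chapters VII and VIII]{SE} and \cite{Na}. If $(y_j)$ is a homogeneous basis of $H^*(X)$, then the image of $H_G^*(X^p)\to H_G^*(X)$ is the $H^*(BG)$-submodule generated by the total Steenrod powers
\[
\operatorname{St}(y_j)=\lambda_j\,y_j\otimes e^{\deg y_j}+(\text{terms in }H^{>\deg y_j}(X)\otimes H^*(BG)),\qquad \lambda_j\ne0.
\]
Write $\alpha\otimes e^k=\sum_j\operatorname{St}(y_j)b_j$ with $b_j\in H^*(BG)$, and let $q$ be the least degree of a $y_j$ with $b_j\neq0$. The component of the sum in $H^q(X)\otimes H^*(BG)$ is non-zero and divisible by $e^q$. Hence $q=D$ and $k\ge D$.
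\end{proof}

For $x\in X^p$ let $\bar x=\frac1p\sum_gx_g$. This is a probability measure on $V$, usually not in $X$. Given a non-empty family $\mathcal T$ of subsets of $V$, called \emph{tests}, put
\[
Z(\mathcal T,\varepsilon)=\{x\in X^p:\ |x_g(T)-\bar x(T)|\le\varepsilon\text{ for all }g\in G,\ T\in\mathcal T\}.
\]
The next claim is a $\Z_p$ version, with one extra logarithm, of the matrix bound in \cite{FHMNV}. That bound is proved by Morse theory. We use Maurey's sampling argument \cite{Pi} and the Johnson--Lindenstrauss lemma \cite{JL} instead.

\begin{clm}
\label{clm:eq}
For $0<\varepsilon<1$, the set $Z(\mathcal T,\varepsilon)$ is the zero set of an equivariant map $X^p\to W^k$ with
\[
k=O\big(p^5\varepsilon^{-2}\log^2(pN)\log(2p|\mathcal T|)\big).
\]
\end{clm}

\begin{proof}
Write $Z=Z(\mathcal T,\varepsilon)$ and regard $X^p$ as a subset of the Euclidean space $\R^{V\times G}$. Let $\mathcal E$ be the set of vectors representing the linear forms $\pm(x_g(T)-\bar x(T))$. It is invariant and has at most $2p|\mathcal T|$ elements. Every $\varphi\in\operatorname{conv}\mathcal E$ has coordinates in $[-1,1]$, and they sum to zero over each orbit $\{v\}\times G$. Put
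\[
\beta=\frac p\varepsilon\ln(2pN),\qquad \psi(\varphi)=\frac{\exp(\beta\varphi)}{\|\exp(\beta\varphi)\|},
\]
where the exponential is taken coordinatewise.

For $x\notin Z$, let $\varphi_x$ be the convex combination of the vectors $y\in\mathcal E$ with weights proportional to $(\langle y,x\rangle-\varepsilon)_+$, and let $\psi_x=\psi(\varphi_x)$. Since $\langle\varphi_x,x\rangle>\varepsilon$, some coordinate of $\varphi_x$ exceeds $\varepsilon/p$, and so $\|\exp(\beta\varphi_x)\|\ge2pN$. Choose in each orbit a coordinate where $\varphi_x\le0$. The restriction of $\psi_x$ to these $N$ coordinates has norm at most $1/(2p)$, while the restriction of an invariant vector $y$ has norm $\|y\|/\sqrt p$. Thus
\[
\|\psi_x-y\|\ge\frac{1-\|\psi_x-y\|}{\sqrt p}-\frac1{2p},
\]
which gives $\|\psi_x-y\|\ge1/(4\sqrt p)$. In other words, $\|P\psi_x\|\ge1/(4\sqrt p)$, where $P$ is the orthogonal projection onto $\R^V\otimes W$.

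Next we find a small net for the image of $\psi$. Let $q=\lceil1100p\beta^2\rceil$. Given $\varphi\in\operatorname{conv}\mathcal E$, let $\varphi'$ be the average of $q$ independent random elements of $\mathcal E$ with mean $\varphi$. By Hoeffding's lemma and Jensen's inequality, each coordinate $\Delta$ of $\varphi'-\varphi$ satisfies
\[
\E(\exp(\beta\Delta)-1)^2\le \exp(2\beta^2/q)-1\le4\beta^2/q.
\]
So for some outcome the vector $\exp(\beta\varphi')/\|\exp(\beta\varphi)\|$ lies within $2\beta/\sqrt q$ of $\psi(\varphi)$. Normalizing at most doubles this distance, whence $\|\psi(\varphi')-\psi(\varphi)\|<1/(8\sqrt p)$. Let $\mathcal N$ be the set of all $\psi(\varphi')$, where $\varphi'$ is an average of $q$ elements of $\mathcal E$. It is invariant, and $|\mathcal N|\le|\mathcal E|^q$.

Let $\tilde\psi_x$ be the convex combination of the points $\nu\in\mathcal N$ with weights proportional to $\big(1/(8\sqrt p)-\|\nu-\psi_x\|\big)_+$. It depends continuously and equivariantly on $x\notin Z$, and $\|P\tilde\psi_x\|^2\ge1/(64p)$.

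Each $P\nu$ has $p$ components in $\R^V$. The Johnson--Lindenstrauss lemma gives a linear map $A\colon\R^V\to\R^k$ with $k=O(p^2\log(p|\mathcal N|))$ such that
\[
|\langle Ay,Ay'\rangle-\langle y,y'\rangle|\le\frac{\|y\|\,\|y'\|}{128p}
\]
for all these components $y,y'$. By the Cauchy--Schwarz inequality, $A\otimes\mathrm{id}$ changes each product $\langle P\nu,P\nu'\rangle$ by at most $1/(128p)$. The same then holds for convex combinations, so $(A\otimes\mathrm{id})P\tilde\psi_x$ is a non-zero vector of $\R^k\otimes W=W^k$. Multiply it by the distance from $x$ to $Z$ and extend by zero on $Z$.
\end{proof}

We will need the following consequence of a theorem of Frankston, Kahn, Narayanan and Park \cite[Theorem 1.6]{FKNP}, which sharpens the main lemma of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}.

\begin{spread}
There is an absolute integer constant $C_0\ge1$ with the following property. Let $\mathcal H$ be a non-empty finite family of $n$-element sets, $n\ge2$, and let $\kappa\ge C_0\log n$. If every set $R$ is contained in at most $\kappa^{-|R|}|\mathcal H|$ members of $\mathcal H$, then $\mathcal H$ has two disjoint members.
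\end{spread}

We now fix the parameters. Put $\Lambda=\lceil\log N\rceil$ and
\begin{gather*}
t=16d\Lambda,\qquad s=4t\Lambda,\qquad w=8ps,\qquad \varepsilon=\frac t{4w}=\frac1{128p\Lambda},\\
r=12\Lambda,\qquad Q=4r+1,\qquad L=4C_0Q\Lambda,\qquad M=2^rw,\qquad m_i=(7/8)^iw.
\end{gather*}
Since $H^D(X)=0$ for $D\ge N$, the theorem is trivial unless $N>Cd(p\log N)^{10}$. As $wQL=O(pd\Lambda^5)$, by taking $C$ large we may assume that
\begin{equation}
\label{eq:small}
4wQL\le N\le2^\Lambda.
\end{equation}

An \emph{array} $\omega$ has $w$ columns, indexed by $[w]=\{1,\dots,w\}$. Column $a$ consists of a \emph{head} $u_a\in V$ and of $r$ \emph{blocks} $B_{a,1},\dots,B_{a,r}\in V^{L-1}$. The heads form the sample that we want to prune. The blocks guide the pruning and are discarded one at a time. For $0\le i\le r$ and a face $F$ of $K$, define the cost
\[
\ell_i(F,a)=
\begin{cases}
M&\text{if some entry of $B_{a,i+1},\dots,B_{a,r}$ is not in $F$},\\
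1&\text{if all these entries are in $F$, but $u_a\notin F$},\\
0&\text{otherwise}.
\end{cases}
\]
Thus $\ell_i\le\ell_{i-1}$, and $\ell_r(F,a)$ is the indicator of $u_a\notin F$. For weights $c\in[0,1]^w$ put
\[
\tau_i(c)=\min_{F\in K}\sum_a c_a\ell_i(F,a).
\]

\begin{define}
\label{def:good}
Let $1\le i\le r$. A vector $c\in[0,1]^w$ is an \emph{$i$-obstacle} for an array if
\begin{itemize}
\item[(1)] $c_a\ge(3/4)^r$ for all but at most $d+1$ columns $a$;
\item[(2)] $\tau_i(c)\ge m_i$;
\item[(3)] for every $A\subset[w]$ with $|A|\le s$ there is a face $F$ such that
\[
\sum_{a\in[w]}c_a\ell_{i-1}(F,a)\le m_{i-1}\quad\text{and}\quad\sum_{a\in A}c_a\ell_{i-1}(F,a)\le\tfrac12m_{i-1}.
\]
\end{itemize}
An array is \emph{$i$-bad} if it has an $i$-obstacle, \emph{bad} if it is $i$-bad for some $i$, and \emph{good} otherwise.
\end{define}

The next claim says that good arrays can be pruned continuously. Its proof is a multiplicative weights procedure, in the spirit of the filters used in robust statistics \cite{DK}. Spending a fresh random block in each round to gain a constant factor is an idea from \cite{ALWZ,FKNP,PP}.

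\begin{clm}
\label{clm:filter}
Let $\Sigma$ be a compact metric space and $\theta\colon\Sigma\to[0,1]^w$ a continuous map. Let $\omega(z)$, $z\in\Sigma$, be good arrays. Suppose that
\begin{itemize}
\item at each point, $\theta_a=1$ for all but at most $d+1$ columns $a$;
\item column $a$ of $\omega(z)$ is locally constant on the set $\{\theta_a>0\}$;
\item for each $z$, some face of $K$ contains all entries of all blocks of $\omega(z)$.
\end{itemize}
Then there is a continuous map $h\colon\Sigma\to(0,1]^w$ such that at each point
\[
\prod_ah_a\ge(3/4)^{rs}\qquad\text{and}\qquad\min_{F\in K}\ \sum_{a:\,u_a\notin F}\theta_ah_a\le m_r.
\]
\end{clm}

\begin{proof}
By induction on $i=0,\dots,r$ we construct a continuous $h$ with
\[
(3/4)^i\le h_a\le1,\qquad \prod_ah_a\ge(3/4)^{is},\qquad\tau_i(\theta h)\le m_i,
\]
where $\theta h$ is the coordinatewise product. For $i=0$ take $h_a=1$. A face containing all blocks costs at most $w=m_0$.

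Suppose that $h$ has been constructed for $i-1$, and put $c=\theta h$. The functions $c_a\ell_j(F,a)$ are continuous on $\Sigma$, since the second factor is bounded and is locally constant where the first is non-zero. Therefore the following sets are open. Let $O$ be the set where $\tau_i(c)<m_i$. For $|A|\le s$, let $O_A$ be the set where every face $F$ violates at least one of the two inequalities in condition (3). The vector $c$ satisfies condition (1) and is not an $i$-obstacle, so these sets cover $\Sigma$.

Take a subordinate partition of unity $\phi_O,\phi_A$, and put
\[
\xi_a=\sum_{A\ni a}\phi_A,\qquad h'_a=h_a\,(1-\xi_a/4).
\]
We have $0\le\xi_a\le1$, $\sum_a\xi_a\le s$ and $1-\xi_a/4\ge(3/4)^{\xi_a}$. This gives the first two required properties of $h'$. On $O$ we have $\tau_i(\theta h')\le\tau_i(c)<m_i$. At a point outside $O$, choose a face $F$ with $\sum_ac_a\ell_{i-1}(F,a)\le m_{i-1}$. Here $\sum_A\phi_A=1$, and $F$ violates the second inequality in (3) for every $A$ with $\phi_A>0$. Hence $\sum_a\xi_ac_a\ell_{i-1}(F,a)>m_{i-1}/2$, and
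\[
\tau_i(\theta h')\le\sum_a(1-\xi_a/4)\,c_a\ell_{i-1}(F,a)\le\tfrac78m_{i-1}=m_i.\qedhere
\]
\end{proof}

We now show that bad arrays are rare, whatever the complex $K$ is. Fix $i\in[r]$. For an array $\omega$ and $j\in\{0,\dots,L-1\}^w$, let $\omega^j$ be the array obtained by exchanging, in each column $a$, the head with entry number $j_a$ of the block $B_{a,i}$. The value $j_a=0$ means no exchange. This is a symmetrization in the manner of Vapnik and Chervonenkis \cite{VC}. The passage to a spread subfamily below is as in \cite{ALWZ,KZ}.

\begin{clm}
\label{clm:count}
For every array $\omega$, there are at most $2^{-s}L^w$ vectors $j$ such that $\omega^j$ is $i$-bad.
\end{clm}

\begin{proof}
Let $\mathcal B$ be the set of these vectors, which we may assume to be non-empty. For each $j\in\mathcal B$ choose an $i$-obstacle $c^j$ for $\omega^j$, and a set of $d+1$ columns outside of which $c^j_a\ge(3/4)^r$. Divide $[0,1]$ into $Q$ \emph{cells} by the points $2/3,(2/3)^2,\dots,(2/3)^{4r}$. Two numbers $b,b'$ in the same cell satisfy
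\begin{equation}
\label{eq:cell}
b'\le\tfrac32b+4^{-r}.
\end{equation}
By the pigeonhole principle there is $\mathcal B_0\subset\mathcal B$, with $|\mathcal B_0|\ge(wQ)^{-d-1}|\mathcal B|$, on which both the chosen set of columns $I$ and the cells of $c_a^j$, $a\in I$, are constant.

Consider all ways to choose a set $J\subset[w]$ and to prescribe, for every $a\in J$, both the value $j_a$ and the cell of $c_a^j$. Let $\mathcal B_1\subset\mathcal B_0$ be the subfamily obeying the prescription. Fix a choice that maximizes $|\mathcal B_1|(L/4)^{|J|}$. Comparison with $J=\emptyset$ gives
\[
|\mathcal B_0|\le|\mathcal B_1|(L/4)^{|J|}\le4^{-|J|}L^w.
\]
It suffices to show that $|J|\ge s-d$, since then \eqref{eq:small} yields
\[
|\mathcal B|\le(4wQ)^{d+1}4^{-s}L^w\le N^{2d}4^{-s}L^w\le2^{-s}L^w.
\]

Suppose that $|J|<s-d$. Identify $j\in\mathcal B_1$ with the set $\{(a,j_a):a\notin J\}$. By maximality, and after summing over the possible cells, the proportion of members of $\mathcal B_1$ containing a given set $R$ is at most $(4Q/L)^{|R|}=(C_0\Lambda)^{-|R|}$. By the spread lemma there are $j,j'\in\mathcal B_1$ with $j_a\ne j'_a$ for all $a\notin J$. Write $c,\ell$ for the obstacle and the costs of $\omega^j$, and $c',\ell'$ for those of $\omega^{j'}$.

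The set $A=I\cup J$ has at most $s$ elements. Let $F$ be the face that condition (3) provides for $\omega^j$, $c$ and $A$. We estimate the cost of this same face in $\omega^{j'}$.

If $a\notin A$, then $c_aM\ge(3/2)^rw>m_{i-1}$, so $\ell_{i-1}(F,a)\ne M$. Thus $F$ contains blocks $i,\dots,r$ of column $a$ of $\omega^j$. Since $j_a\ne j'_a$, the head of $\omega^{j'}$ in this column is an entry of block $i$ of $\omega^j$. The later blocks of the two arrays agree. Hence $\ell'_i(F,a)=0$.

If $a\in A$, then $\ell'_i(F,a)\le\ell_{i-1}(F,a)$. This is clear when the right side equals $M$. Otherwise $F$ contains blocks $i,\dots,r$ of this column of $\omega^j$, and the head of $\omega^{j'}$ either lies in $F$ or equals the head of $\omega^j$. Moreover, $c_a$ and $c'_a$ lie in the same cell. By \eqref{eq:cell},
\[
\sum_{a\in[w]}c'_a\ell'_i(F,a)\le\frac32\sum_{a\in A}c_a\ell_{i-1}(F,a)+4^{-r}wM\le\frac34m_{i-1}+2^{-r}w^2<m_i.
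\]
The last step uses $m_{i-1}\ge(7/8)^rw$ and $w(4/7)^r\le\big(2(4/7)^{12}\big)^\Lambda<1/8$. This contradicts condition (2) for $c'$.
\end{proof}

Claim \ref{clm:count} controls random arrays whose heads and blocks have the same distribution. The tests allow the two distributions to differ. We pass from one to the other by the hybrid argument of cryptography, changing one head at a time.

\begin{clm}
\label{clm:tests}
There is a non-empty family $\mathcal T$ of at most $wN^{wrL}$ tests with the following property. Let $x,y$ be probability measures on $V$ with $|x(T)-y(T)|\le\varepsilon$ for all $T\in\mathcal T$. Draw the heads of an array from $y$ and the entries of its blocks from $x$, all independently. Then the array is bad with probability at most $2N^{-8d}$.
\end{clm}

\begin{proof}
Let $\delta(\omega)$ be the least number of heads that must be replaced by other vertices to make $\omega$ bad, with $\delta(\omega)=\infty$ if this is impossible. Fix a column $a$ and all entries of the array other than $u_a$. As a function of $u_a$, the number $\delta$ is either constant or takes two consecutive finite values. Therefore
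\[
2^{-\delta}=b\,\big(1+\mathbf 1_T(u_a)\big)
\]
for some $b\ge0$ and $T\subset V$. Let $\mathcal T$ consist of these sets $T$, one for each choice of $a$ and of the other entries. An array has at most $wrL$ entries, so $|\mathcal T|\le wN^{wrL}$.

Let $E_a$ be the expectation of $2^{-\delta}$ when the first $a$ heads are drawn from $y$ and all other entries from $x$. Conditioning on everything except $u_a$ gives $E_a\le(1+\varepsilon)E_{a-1}$. The probability in the claim is therefore at most
\[
E_w\le\exp(t/4)\,E_0\le2^{t/2}E_0.
\]

To bound $E_0$, draw all entries of $\omega$ from $x$. Fix $i\in[r]$, a set $J$ of $t$ columns, and a vertex for each of these columns. Let $\tilde\omega$ be the array in which these vertices replace the heads in $J$. For each of the $L^{w-t}$ vectors $j$ that vanish on $J$, the array $\tilde\omega^j$ has the same distribution as $\tilde\omega$. Averaging over these $j$ and applying Claim \ref{clm:count}, we see that $\tilde\omega$ is $i$-bad with probability at most $L^t2^{-s}$. The union bound and \eqref{eq:small} give
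\[
\Pr(\delta\le t)\le r\,(wNL)^t\,2^{-s}\le N^{2t+1}2^{-4t\Lambda}\le2^{-t}.
\]
Hence $E_0\le2^{1-t}$ and $E_w\le2^{1-t/2}\le2N^{-8d}$.
\end{proof}

We can now construct the midpoint and solve the extension problem.

\begin{clm}
\label{clm:ext}
Let $Z=Z(\mathcal T,\varepsilon)$, with $\mathcal T$ as in Claim \ref{clm:tests}. For every $\alpha\in f^*H^*(Y)$, the class $\alpha\otimes1$ extends to $H_G^*(Z)$.
\end{clm}

\begin{proof}
Let $G$ act freely on $S^{2d+1}\subset S^\infty=EG$ by roots of unity, and view $S^{2d+1}$ as a join of $2p$-gons. Choose an invariant linear triangulation of the polyhedron $Z\times S^{2d+1}$ in which $X\times S^{2d+1}$ is a subcomplex and every simplex projects into a product of $p$ faces of $K$. Let $\Sigma$ be its $(d+1)$-skeleton. We will construct a $G$-invariant map $\rho\colon\Sigma\to X$.

\smallskip
\emph{Choosing samples.} A \emph{sample} is a family of $p$ arrays, indexed by $G$, that have the same heads. Its $a$th column consists of the $a$th columns of these arrays. It is \emph{bad} if one of the arrays is bad. Let $\sigma$ be a simplex of $\Sigma$, and let $x\in Z$ be the projection of its barycenter. Let $\mu_\sigma$ be the distribution of the sample whose heads are drawn from $\bar x$ and whose $g$th array has block entries drawn from $x_g$, all independently. The group acts on samples by permuting the arrays, and $g\mu_\sigma=\mu_{g\sigma}$. By Claim \ref{clm:tests}, a sample from $\mu_\sigma$ is bad with probability at most $\eta=2pN^{-8d}$. We take the triangulation so fine that $\mu_{\sigma'}$ and $\mu_\sigma$ are within total variation distance $\eta$ whenever $\sigma'\subset\sigma$.

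We will fix one sample $\omega_\sigma$ for each $\sigma$. A \emph{pattern ending at $\sigma$} is a chain of non-empty simplices $\sigma_0\subsetneq\dots\subsetneq\sigma_q=\sigma$, together with integers $a_0,\dots,a_q\in\{0,\dots,w\}$. It determines a partial sample: column $a$ is copied from $\omega_{\sigma_i}$ for the least $i$ with $a\le a_i$, and is left blank if there is no such $i$. The \emph{risk} of the pattern is the probability of obtaining a bad sample when the blank columns are filled in from a fresh sample with distribution $\mu_\sigma$.

By induction on the dimension, we choose $\omega_\sigma$ in the support of $\mu_\sigma$ so that the average risk of the patterns ending at $\sigma$ is at most $(\dim\sigma+1)\eta$. Suppose this has been done in lower dimensions, and draw $\omega_\sigma$ from $\mu_\sigma$. A pattern with $q=0$ has expected risk at most $\eta$. For $q>0$, the expected risk exceeds by at most $\eta$ the risk of the pattern obtained by deleting $\sigma_q$ and $a_q$. Each pattern ending at a proper face of $\sigma$ arises in this way exactly $w+1$ times. So the expected average risk is at most $(\dim\sigma+1)\eta$, and a suitable outcome exists. Since $G$ acts freely on the simplices, we can make this choice for one simplex in each orbit and put $\omega_{g\sigma}=g\omega_\sigma$.

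At most $((d+2)(w+1))^{d+2}\le N^{6d}$ patterns end at any given simplex. The sum of their risks is at most $2p(d+2)N^{-2d}<1$. A pattern without blank columns has risk $0$ or $1$. Therefore no such pattern gives a bad sample.

\smallskip
\emph{Interpolating.} Let $z\in\Sigma$ lie in the simplex $\sigma_0\subsetneq\dots\subsetneq\sigma_q$ of the barycentric subdivision, with barycentric coordinates $\lambda_0,\dots,\lambda_q$. Cut $[0,w]$ into consecutive closed intervals $I_0,\dots,I_q$ of lengths $w\lambda_0,\dots,w\lambda_q$. Define a sample $\omega(z)$ by copying column $a$ from $\omega_{\sigma_i}$ for the least $i$ with $a-\frac12\in I_i$. Put
\[
\theta_a(z)=\Big(2\max_i\operatorname{length}\big(I_i\cap[a-1,a]\big)-1\Big)_+.
\]
Zero coordinates do not affect these definitions, so they are consistent on $\Sigma$, and $\theta$ is continuous. There are at most $q\le d+1$ cut points, so at most $d+1$ columns have $\theta_a<1$. If $\theta_a(z)>0$, then $a-\frac12$ is interior to one of the intervals, so column $a$ is constant near $z$. Both $\theta$ and the heads of $\omega(z)$ are $G$-invariant.

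The sample $\omega(z)$ comes from a pattern without blank columns, so its arrays are good. If $\sigma_q$ projects into the product of faces $\prod_gF_g$, then all block entries of the $g$th array lie in $F_g$. Thus Claim \ref{clm:filter} applies to the arrays with index $0\in G$ and provides a map $h$.

\smallskip
\emph{The midpoint.} Put $H_a(z)=\prod_{g\in G}h_a(gz)$, and define a measure $\nu_z$ on $V$ by
\[
\nu_z(v)=\sum_{a:\,u_a=v}\theta_a(z)H_a(z),
\]
where the $u_a$ are the heads of $\omega(z)$. This measure is continuous and $G$-invariant in $z$. Since $H_a\le h_a$, there is a face $F$ with $\nu_z(V\setminus F)\le m_r$. On the other hand, $\prod_aH_a\ge(3/4)^{prs}$, and at least $w/2=4ps$ columns have $\theta_a=1$. One of them satisfies
\[
H_a\ge(3/4)^{r/4}=(27/64)^\Lambda>\big(2(7/8)^{12}\big)^\Lambda\ge m_r.
\]
Hence the function $v\mapsto(\nu_z(v)-m_r)_+$ is non-zero and is supported in $F$. Normalizing it to a probability measure defines a continuous invariant map $\rho\colon\Sigma\to X$.

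Suppose that $z\in\Sigma$ projects to a point $x$ of the diagonal $X$. Let $\sigma$ be the simplex containing $z$ in its relative interior. The barycenters of the faces of $\sigma$ project to points of the diagonal whose supports lie in the support of $x$. So all heads of $\omega(z)$ lie in the support of $x$, and the segment from $\rho(z)$ to $x$ stays in $X$. Thus on $\Sigma'=\Sigma\cap(X\times S^{2d+1})$ the map $\rho$ is invariantly homotopic to the projection.

\smallskip
\emph{Extending.} The space $Z\times_GEG$ is obtained from $\Sigma/G$ by attaching cells of dimension at least $d+2$. Since $\pi_j(Y)=0$ for $j>d$, the map $f\circ\rho$ extends to $\tilde f\colon Z\times_GEG\to Y$. Likewise, $X\times BG$ is obtained from $\Sigma'/G$ by attaching such cells, so the homotopy above extends as well. The restriction of $\tilde f$ to $X\times BG$ is therefore homotopic to $f$ composed with the projection to $X$. If $\alpha=f^*y$, then $\tilde f^*y$ is the required class.
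\end{proof}

To finish the proof of Theorem \ref{thm:main}, apply Claim \ref{clm:eq} to $Z(\mathcal T,\varepsilon/2)$, which lies in the interior of $Z=Z(\mathcal T,\varepsilon)$ in $X^p$. We have $p\le N$, $\varepsilon^{-1}=O(p\Lambda)$ and $\log(2p|\mathcal T|)=O(wrL\Lambda)=O(pd\Lambda^6)$. Hence
\[
k=O\big(p^5\cdot p^2\Lambda^2\cdot\Lambda^2\cdot pd\Lambda^6\big)=O\big(d\,p^8\log^{10}N\big).
\]
By Claims \ref{clm:ext} and \ref{clm:red}, every non-zero homogeneous class in $f^*H^*(Y)$ has degree at most $k$. \qed

\begin{rem}
We have not optimized the power of $\log N$. For bounded $d$ the factorization theorem of \cite{FHMNV} is stronger than Theorem \ref{thm:main}: it has the sharp power $2$ and applies to all coefficients. Our argument compares $p$ points at a time, and so gives nothing in characteristic zero.
\end{rem}

These two limitations suggest the following questions.

\begin{que}
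Is the mod $2$ cup length of every simplicial complex with $N$ vertices $O(\log^2N)$? That is, is $\R P^n$ the cheapest space of cup length $n$, up to a constant factor in the exponent?
\end{que}

\begin{que}
Are the rational cup length and the Lusternik--Schnirelmann category of a connected complex with $N$ vertices bounded by a power of $\log N$?
\end{que}

\end{document}
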